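\documentclass[10pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{The uniqueness threshold for unbounded solutions of the Liouville equation with a Sobolev force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Liouville equation of Newtonian mechanics with a time-independent force in $W^{1,q}(\T^d)$, we find the exponent $q$ which separates uniqueness from non-uniqueness of nonnegative $L^p$-solutions. For $d/2<q<d-1$ the threshold is the curve $q=\frac{(d-1)(2p'+d)}{2(p'+2d-3)}$. Above the threshold all solutions are Lagrangian. Below it, a Baire generic potential admits non-Lagrangian solutions with bounded initial data. We also determine the threshold for time-dependent forces under space-time integrability assumptions. The proof combines an X-ray estimate in a frame moving with the flow and a convex integration scheme in phase space.
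\end{abstract}

\tableofcontents

\section{Introduction}
In this paper we determine how much integrability is needed for uniqueness of nonnegative solutions to the Liouville, or linear Vlasov, equation
\begin{equation}\label{L}
\partial_tf+v\cdot\nabla_xf+\dv_v(Ff)=0
\end{equation}
on $\T^d\times\R^d$, when the force $F$ has one Sobolev derivative. Here $f$ is the phase space density of particles obeying Newton's law $\ddot x=F$. The basic example is a potential force $F=-\nabla\phi(x)$.

\textbf{Main result.} For $n\ge1$, $1<p<\infty$ and $p'=p/(p-1)$, set
\begin{equation}\label{Q}
Q_n(p):=\min\Big\{\frac{p'}2,\ \frac{n(2p'+n+1)}{2(p'+2n-1)}\Big\},\qquad Q_n(1):=n .
\end{equation}
The second entry is strictly smaller exactly when $p'>n+1$. We show that for time-independent $F\in W^{1,q}$, nonnegative $L^p$-solutions are unique if $q>Q_{d-1}(p)$. If $q<Q_{d-1}(p)$, uniqueness fails for a generic potential. See Theorem \ref{main} for the full statement and Theorem \ref{main2} for time-dependent forces.

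\textbf{State of the art: general vector fields.} Consider a divergence-free $W^{1,q}$ field in $\R^N$. DiPerna and Lions \cite{DL} proved that $L^p$-solutions of the continuity equation are unique and transported by a flow if $q\ge p'$. Ambrosio \cite{A} treated bounded solutions for $BV$ fields. Some integrability is necessary, as was shown by convex integration in \cite{MSz,MSa}. Following work of Caravenna and Crippa \cite{CC}, Bru\`e, Colombo and De Lellis \cite{BCD} proved uniqueness of nonnegative solutions for $\frac1q+\frac{N-1}{Np}<1$. Bru\`e, Colombo and Kumar \cite{BCK} showed that this range is sharp. Giri and Sorella \cite{GS} constructed counterexamples with autonomous Hamiltonians, which are allowed to be rough in all phase space variables.

\textbf{Kinetic regime.} The field $(v,F(x))$ in \eqref{L} is much more constrained, since half of it is fixed and the other half cannot depend on $v$. This structure was used in \cite{B,H} to treat $BV$ forces, and by Champagnat and Jabin \cite{CJ} to construct the flow for bounded $H^{3/4}$ forces. The counterexamples listed above do not have this form. Li \cite[Section 1.5]{Li} recently asked whether \eqref{L} has non-Lagrangian solutions for Sobolev forces below the threshold of \cite{CJ}, and identified the fixed component $v$ as an obstacle to convex integration.

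\textbf{Our contribution.} We solve the analogue for Newton's law of the problem settled in \cite{BCD,BCK}, up to the critical curve itself. The main point is the range $d/2<q<d-1$, where the threshold is the second entry of \eqref{Q}. The remaining range follows from simpler versions of the same arguments, and we include it for completeness. Our non-Lagrangian solutions are necessarily unbounded, so they do not bear on the optimality of \cite{CJ}.

\textbf{Proof and main novelties.} We use $x_1$ as time, which leaves $n=d-1$ space variables. Both directions then reduce to one question: is a $W^{1,q}$ function integrable along a family of curves with bounded total acceleration and $L^p$ phase space density?
\begin{itemize}
\item Above the threshold the answer is yes. Such curves are nearly straight on most short time windows, so an X-ray estimate limits the time they spend where the gradient is large. We use a restricted weak type version of Drury's estimate \cite{D}, which we prove directly.
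\item To deduce uniqueness, we blow up the equation around a regular trajectory. In the moving frame the nonlinear part of the force tends to zero in $W^{1,q}$, and it cannot push particles away. The choice of the trajectory uses the Lipschitz estimate for flows of Crippa and De Lellis \cite{CDL}.
\item Below the threshold we gather particles in channels of width $\ell$ and length $\delta$, inside which the force acts. The particles oscillate across the channel at a speed of almost $(\ell/\delta)^{1/2}$. This lowers their phase space density while keeping the total acceleration bounded, and it is needed to reach the sharp exponent.
\end{itemize}
Iterating on an $L^1$ flux defect with concentrated densities is due to Modena and Sz\'ekelyhidi \cite{MSz}. Moving concentrated mass with a localised field is the mechanism of \cite{K,BCK}.

\textbf{Further literature.} Almost everywhere non-uniqueness of trajectories of Sobolev fields is studied in \cite{PS,K}. For the Lagrangian structure of the Vlasov--Poisson system, see \cite{ACF2}.

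\textbf{Organisation of the paper.} Section \ref{s2} contains the definitions, the main results and the change of variables. In Section \ref{s3} we state three propositions and deduce the theorems. The two propositions on uniqueness are proved in Sections \ref{s4} and \ref{s5}. The convex integration scheme is set up in Section \ref{s6} and estimated in Section \ref{s7}.

\paragraph{Notation.} $B_r$ is the open ball of radius $r$ about the origin, $|S|$ is the Lebesgue measure of $S$, and $\#$ denotes push-forward. Absolutely continuous measures are identified with their densities. If $z$ is a random curve on a finite measure space $(\Omega,\PP)$, its \emph{occupation measure} is the image of $ds\otimes\PP$ under $(s,\omega)\mapsto(s,z(s,\omega))$, with $s$ ranging over the domain of the curve. We fix Borel representatives of all functions.

\section{Lagrangian solutions and main result}\label{s2}
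\subsection{Lagrangian solutions}
\begin{dfn}
A \emph{solution} to \eqref{L} on $[0,T]$ with datum $f_0$ is a family of nonnegative functions $f(t)\in L^1(\T^d\times\R^d)$, weakly continuous in $t$ as measures, such that $f(0)=f_0$, the function $(1+|v|+|F|)f$ is integrable in $(t,x,v)$, and \eqref{L} holds in the sense of distributions.
\end{dfn}

A \emph{trajectory} is an absolutely continuous curve $\Gamma=(X,V)$ with $\dot X=V$ and $\dot V=F(t,X)$ a.e. We lift trajectories to $\R^{2d}$ when convenient. For $F\in L^1(0,T;W^{1,1})$ we use the following two results, both of which can be found in \cite{ACF}.

\emph{Superposition principle.} For every solution $f$ there is a finite measure $\PP$ on trajectories such that $\Gamma(t)$ has law $f(t)$ for all $t$.

\emph{Maximal regular flow.} For a.e.\ $z$ there are a time $T_z\in(0,T]$ and a trajectory $\bar\Gamma(\cdot,z)$ on $[0,T_z)$ starting at $z$, which is unbounded if $T_z<T$, such that
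\begin{equation}\label{comp}
\bar\Gamma(t)_\#\big(1_{\{T_z>t\}}dz\big)\le dz\qquad\text{for all }t .
\end{equation}
This flow is unique up to null sets.

\begin{dfn}
A solution is \emph{Lagrangian} if $T_z=T$ for $f_0$-a.e.\ $z$ and $f(t)=\bar\Gamma(t)_\#f_0$ for all $t<T$.
\end{dfn}
In particular, a Lagrangian solution is determined by its datum.

\subsection{Main result}
\begin{theorem}\label{main}
Let $d\ge2$, $1\le p<\infty$, $1<q<\infty$ and $T>0$.
\begin{enumerate}
\item[(i)] If $q>Q_{d-1}(p)$ and $F\in W^{1,q}(\T^d,\R^d)$, then every solution $f\in L^p((0,T)\times\T^d\times\R^d)$ is Lagrangian.
\item[(ii)] If $q<Q_{d-1}(p)$, the following holds for $F=-\nabla\phi$ and a residual set of $\phi\in W^{2,q}(\T^d)\cap C(\T^d)$. There is a compactly supported stationary solution in $L^p$ which is not Lagrangian. Moreover, some bounded, compactly supported datum has two distinct solutions in $L^\infty(0,T;L^p)$.
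\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
Let $d\ge1$, $1\le p<\infty$ and $1<q<\infty$.
\begin{enumerate}
\item[(i)] If $q>Q_d(p)$ and $F\in L^q(0,1;W^{1,q})$, then every solution $f\in L^p((0,1)\times\T^d\times\R^d)$ is Lagrangian.
\item[(ii)] If $q<Q_d(p)$, there are a force $F=-\nabla_x\phi\in L^q(0,1;W^{1,q})$ and a smooth, compactly supported datum with two distinct solutions in $L^p((0,1)\times\T^d\times\R^d)$.
\end{enumerate}
\end{theorem}

\begin{rem}
\begin{enumerate}
\item[(i)] For $d=3$, the threshold in Theorem \ref{main} is $\frac{2p'+3}{p'+3}$ if $p\le\frac32$, and $\frac{p'}2$ if $p\ge\frac32$.
\item[(ii)] By superposition, Theorem \ref{main} (ii) implies that for $1<q<d-1$ and generic $\phi$, Newton's equation has more than one solution for a set of initial data of positive measure.
\item[(iii)] We do not decide the case of equality in either theorem. We also do not treat signed solutions, or other time integrability exponents in Theorem \ref{main2}.
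\end{enumerate}
\end{rem}

\subsection{Reformulation via a change of the time variable}
Let $F=(F_1,F')$ be time-independent and $n=d-1$. Write $x=(s,y)$ and $v=v_1(1,u)$ with $y,u\in\R^n$. A trajectory with $v_1>0$ can be parametrised by $s$, and then solves
\begin{equation}\label{graph}
\dot y=u,\qquad \dot u=\frac{F'-uF_1}{v_1^2},\qquad \dot v_1=\frac{F_1}{v_1}.
\end{equation}
If $F=-\nabla\phi$ is smooth, we can replace $v_1$ by the conserved energy $E=\frac12|v|^2+\phi$. Then $v_1=V_\phi$ and $\dot u=\cF[\phi]$, where
\begin{equation}\label{law}
V_\phi:=\Big(\frac{2(E-\phi)}{1+|u|^2}\Big)^{1/2},\qquad \cF[\phi]:=V_\phi^{-2}\,(u\,\partial_s\phi-\nabla_y\phi).
\end{equation}
Equivalently, with $\zeta_\phi(x,u,E):=\zeta(x,V_\phi\cdot(1,u))$ for a smooth function $\zeta(x,v)$,
\begin{equation}\label{chain}
\big(\partial_s+u\cdot\nabla_y+\cF[\phi]\cdot\nabla_u\big)\zeta_\phi=V_\phi^{-1}\big(v\cdot\nabla_x\zeta-\nabla\phi\cdot\nabla_v\zeta\big)_\phi .
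\end{equation}
For fixed $x$ we have $dv=V_\phi^{n-1}(1+|u|^2)^{-1}du\,dE$.

\section{Structure and conclusion of the proof}\label{s3}
\paragraph{Step 1: A trace inequality along curves.}
\begin{prop}\label{trace}
Let $q>\max\{1,Q_n(p)\}$ and $A\ge1$. There are $\vartheta\in(0,1]$ and $C$ with the following property. Let $y:[-1,\sigma]\to\overline{B}_{1/2}\subset\R^n$ be a random $W^{2,1}$ curve on a probability space, with random $\sigma\in[0,1]$. Assume that
\[
|\dot y|\le1,\qquad\int_{-1}^\sigma|\ddot y|\,dt\le A,
\]
and that the occupation measure of $(y,\dot y)$ has a density $g$ with $\|g\|_{L^p}\le A$. Then for all $G$,
\[
\EE\Big(\int_0^\sigma|G(t,y(t))|\,dt\Big)^\vartheta\le C\|G\|^\vartheta_{L^q(0,1;W^{1,q}(B_1))}.
\]
\end{prop}

\paragraph{Step 2: Absence of branching.} Let $m\ge n$. Write $z=(y,w)\in\R^n\times\R^m$, and let $u$ denote the first $n$ components of $w$. For a bounded, Lipschitz, matrix-valued function $\mathsf B$ and $F\in L^q(s_0,s_1;W^{1,q}(\R^n))$, consider
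\begin{equation}\label{ode}
\dot y=u,\qquad\dot w=\mathsf B(w)F(s,y).
\end{equation}
\begin{prop}\label{nobranch}
Let $q>\max\{1,Q_n(p)\}$ and $0<s_1-s_0\le1$. Let $z,\bar z$ be uniformly bounded, absolutely continuous random solutions to \eqref{ode} on $[s_0,s_1]$ with $z(s_0)=\bar z(s_0)$. Assume that the occupation measure of $\bar z$ has a bounded density, and that of $z$ has a density in $L^p$. Then $z=\bar z$ almost surely.
\end{prop}

\paragraph{Step 3: The main iterative proposition.} Let $\eta=\eta(n)>0$ be small. We use the variables $(s,y)\in\T^{1+n}$, $|u|<\eta$ and $|E-\frac12|<\eta$, and set
\[
\cX:=W^{2,q}(\T^{1+n})\cap C(\T^{1+n}),\qquad\cX_\eta:=\{\phi\in\cX:\|\phi\|_\infty<\eta\}.
\]
Let $\cF[\phi]$ be either as in \eqref{law} or equal to $-\nabla_y\phi$. In both cases $\cF:\cX_\eta\to L^1$ is continuous and, with $\nabla=\nabla_{s,y}$,
\begin{equation}\label{close}
|\cF[\phi]+\nabla_y\phi|\le C\eta|\nabla\phi| .
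\end{equation}
Fix an open subset $\cO$ of this domain contained in $\{0<s<1,\ |y|<\frac12\}$. A \emph{subsolution} is a pair $g\in L^\infty\cap C(\T;L^1)$, $J\in L^1$, both vanishing a.e.\ outside $\cO$, such that
\begin{equation}\label{sub}
\partial_sg+u\cdot\nabla_yg+\dv_uJ=0
\end{equation}
and $g$ has a positive lower bound on each compact subset of $\cO$. Its \emph{defect} with respect to $\phi$ is $J-\cF[\phi]g$.

\begin{prop}[Main iterative proposition]\label{iter}
Let $p>1$ and $1<q<Q_n(p)$. There is $C_0=C_0(n)$ such that the following holds. Let $\phi\in\cX_\eta$ be smooth, let $(g,J)$ be a subsolution with $\|J-\cF[\phi]g\|_{L^1}<r$, and let $\varsigma\in(0,1)$. Then there are $\phi'\in\cX_\eta$ and a subsolution $(g',J')$, equal to $(g,J)$ outside a compact subset of $\cO$, such that
\begin{gather}
\|\phi'-\phi\|_\cX+\|g'-g\|_{L^p}+\|g'-g\|_{C(\T;L^1)}\le\varsigma,\qquad g'\ge(1-\varsigma)g,\label{it1}\\
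\|(g'-g)\nabla\phi'\|_{L^1}<C_0r,\qquad\|J'-\cF[\phi']g'\|_{L^1}<r/2 .\label{it2}
\end{gather}
\end{prop}

All our solutions to \eqref{sub} come from families of curves. Given a weight $a(z)\ge0$ on labels $z=(y,u,E)$ and $C^{1,1}$ curves $\gamma_z$, put $\Phi_s(z)=(\gamma_z(s),\dot\gamma_z(s),E)$. By the chain rule, the pair
\begin{equation}\label{bundle}
g(s)=(\Phi_s)_\#(a\,dz),\qquad J(s)=(\Phi_s)_\#\big(\ddot\gamma_z(s)\,a\,dz\big)
\end{equation}
solves \eqref{sub}. We call it the \emph{bundle} of $\gamma$ with weight $a$.

\paragraph{Step 4: Conclusion.}
\begin{proof}[Proof of part (i) of Theorems \ref{main} and \ref{main2}]
Let $\PP$ represent $f$, and write $\bar\Gamma=(\bar X,\bar V)$ for the regular trajectory starting at $\Gamma(0)$. It suffices to show that $\Gamma=\bar\Gamma$ a.s.\ as long as $\bar\Gamma$ is defined. Indeed, $\Gamma$ is bounded, so $\bar\Gamma$ is then defined up to time $T$. On the event $\{f_0(\Gamma(0))\le M\}$, the law of $\bar\Gamma(t)$ has density at most $M$ by \eqref{comp}.

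For Theorem \ref{main2}, restrict further to the event that both curves are defined and bounded by $M$ on $[0,s_1]$. Cut off $F$ outside a large ball and apply Proposition \ref{nobranch} with $m=n=d$ and $\mathsf B=\mathrm{Id}$. Since $M$ and $s_1$ are arbitrary, the claim follows.

For Theorem \ref{main}, we first show that $\bar V$ a.s.\ never vanishes. If it does and $|\bar V(0)|>\epsilon$, then $\int|F(\bar X)|1_{\{|\bar V|\le\epsilon\}}dt\ge\epsilon$. On $\{f_0(\Gamma(0))\le M\}$ this event has measure at most $CM\epsilon^{d-1}$, which tends to zero with $\epsilon$.

Extend both curves to small negative times by the backward regular flow. Suppose that, with positive measure, they branch at a time
\[
t_*=\sup\{t:\Gamma=\bar\Gamma\text{ on }[0,t]\}<T_{\Gamma(0)}.
\]
After permuting and reflecting coordinates we may assume $\bar V_1(t_*)>0$. By countable additivity there are rational numbers $t_0<t_1$, $s_0<s_1\le s_0+1$ and $M$ such that the following holds on a set of positive measure:
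\begin{itemize}
\item $t_0<t_*<t_1$ and $f_0(\Gamma(0))\le M$;
\item on $[t_0,t_1]$ both curves are defined and bounded by $M$, and $V_1,\bar V_1\ge1/M$;
\item $X_1(t_0)<s_0<X_1(t_*)<s_1<\min\{X_1(t_1),\bar X_1(t_1)\}$.
\end{itemize}
Parametrise both curves by $s\in[s_0,s_1]$. They solve \eqref{graph}, which after a cut-off has the form \eqref{ode} with $n=d-1$ and $w=(u,v_1)$. Since $ds=v_1dt$, their occupation densities are at most $C(1+\int_0^Tf\,dt)$ and $C$, respectively. By Proposition \ref{nobranch} the reparametrised curves coincide. As $dt/ds=1/v_1$, it follows that $\Gamma=\bar\Gamma$ near $t_*$, a contradiction.
\end{proof}

\begin{proof}[Proof of part (ii) of Theorems \ref{main} and \ref{main2}]
Since $Q_n$ is continuous at $p=1$, we may assume $p>1$.

\emph{The initial subsolution.} Let $\varrho>0$ be smooth and $1$-periodic, and let $(g_0,J_0)$ be the bundle of
\[
\gamma_z(s)=\varrho(s)\,(y\cos2\pi s+u\sin2\pi s).
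\]
As weight we take a product of smooth bumps supported sufficiently close to $(0,0,\frac12)$. Set $\cO=\{g_0>0,\ 0<s<1\}$. The Jacobian of $\Phi_s$ is $(2\pi\varrho^2)^n$. Hence $(g_0,J_0)$ is a smooth subsolution, and the slices of $\cO$ satisfy
\begin{equation}\label{slice}
|\cO_s|=\mathrm{const}\cdot\varrho(s)^{2n}.
\end{equation}

\emph{The iteration.} We use the Banach--Mazur game, in which two players alternately choose nested non-empty open sets. A set is residual if the second player can force the intersection to lie in it \cite[Theorem 8.33]{Ke}.

At stage $k\ge0$, choose a smooth $\phi$ in the opponent's set $\mathcal U_k\subset\cX_\eta$. Apply Proposition \ref{iter} to $\phi$ and $(g_k,J_k)$ with $r=2^{-k}r_0$, where $r_0$ is chosen at the first move to exceed the norm of the defect. Take $\varsigma\le2^{-k-2}$ so small that $\phi'\in\mathcal U_k$, and let $(g_{k+1},J_{k+1})=(g',J')$. Reply with the set of all potentials in $\mathcal U_k$ which satisfy \eqref{it2} in place of $\phi'$. This set is open because $g_k$ and $g_{k+1}$ are bounded.

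Let $\phi$ lie in the intersection. By \eqref{it1} and \eqref{it2},
\begin{equation}\label{conv}
g_k\to g\ \text{ in }L^p\cap C(\T;L^1),\qquad g_k\nabla\phi\to g\nabla\phi\ \text{ and }\ J_k-\cF[\phi]g_k\to0\ \text{ in }L^1 .
\end{equation}
Moreover, $g(0)=g_0(0)$, $g\ge g_0/2$, and $g=0$ a.e.\ outside $\cO$. Hence such a sequence exists for a residual set of $\phi\in\cX_\eta$.

\emph{Theorem \ref{main2}.} Take $n=d$ and $\cF[\phi]=-\nabla_y\phi$. Then $\int g\,dE$ solves \eqref{L}. Choose two different functions $\varrho$ which agree near $s=0$, with the same weight, and let $\phi$ belong to both residual sets. The two solutions have the same smooth datum. By \eqref{slice}, their positivity sets differ.

\emph{Theorem \ref{main}.} Take $n=d-1$, $\cF$ as in \eqref{law}, and $\varrho$ with $\max\varrho\ge3\min\varrho$. Let $f\,dx\,dv$ be the image of $V_\phi^{-1}g\,dx\,du\,dE$ under $v=V_\phi\cdot(1,u)$. Then $f\in L^p$ has compact support and $f\nabla\phi\in L^1$.

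Test \eqref{sub} for $(g_k,J_k)$ with $\zeta_{\tilde\phi}$, where $\tilde\phi$ is smooth, and use \eqref{chain}. Since $g_k$ is bounded, we can let $\tilde\phi\to\phi$ in $\cX$ and obtain
\[
\Big|\int g_kV_\phi^{-1}\big(v\cdot\nabla_x\zeta-\nabla\phi\cdot\nabla_v\zeta\big)_\phi\Big|\le C_\zeta\|J_k-\cF[\phi]g_k\|_{L^1}.
\]
By \eqref{conv}, $f$ is a stationary solution.

Suppose $f$ is Lagrangian on some time interval, and let $S=\{f>0\}$. For each $t$, the map $\bar\Gamma(t)$ sends a.e.\ point of $S$ into $S$. Thus $\bar\Gamma(t)_\#1_S\le1_S$ by \eqref{comp}, and equality holds because the masses agree. So $1_S$ is a stationary solution. Testing with functions of $s$ shows that
\[
\int v_11_S(s,y,v)\,dy\,dv=\int_{\cO_s}\frac{V_\phi^n}{1+|u|^2}\,dy\,du\,dE
\]
is a.e.\ constant in $s$. For small $\eta$ the last integrand lies in $[\frac12,2]$, which contradicts \eqref{slice}.

Now represent $f$ by a measure on trajectories over $[0,T]$ and restrict it to $\{f(\Gamma(0))\le M\}$. This gives solutions $f_M(t)\le f$ with data $f1_{\{f\le M\}}$, which increase to $f$. Hence some $f_M$ is not Lagrangian. On the other hand, a.e.\ regular trajectory conserves $\frac12|v|^2+\phi$, as one sees by mollifying $\phi$ and using \eqref{comp}. So the flow is global, and it transports the same datum to a bounded, compactly supported solution.

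Finally, $f(x,v/\lambda)$ is a non-Lagrangian stationary solution for the potential $\lambda^2\phi$. The conclusion therefore holds on a residual subset of $\bigcup_{\lambda\in\mathbb N}\lambda^2\cX_\eta=\cX$.
\end{proof}

\section{Proof of Proposition \ref{trace}}\label{s4}
\subsection{Reduction to a single scale}
Normalise the norm of $G$ to $1$. After a cut-off, $G(t,\cdot)$ is supported in $B_1$. Null sets in $(t,y)$ play no role, since the occupation measure is absolutely continuous. If $q>n$, the claim follows from $W^{1,q}\subset L^\infty$. So let $q\le n$, which forces $n\ge2$ and $p>1$.

For dyadic $\ell\le1$, let $G_\ell$ and $K_\ell$ be the averages of $G(t,\cdot)$ and $|\nabla G(t,\cdot)|$ over the dyadic cubes of side $\ell$. Then $\|K_\ell\|_{L^q}\le C$, and $|G_{\ell/2}-G_\ell|\le C\ell K_\ell$ by Poincar\'e's inequality. Hence, a.s.,
\[
\int_0^\sigma|G(t,y(t))|\,dt\le C+C\sum_\ell Z_\ell,\qquad Z_\ell:=\ell\int_0^\sigma K_\ell(t,y(t))\,dt .
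\]
It suffices to find $\vartheta\in(0,1]$ and $b>0$ such that
\begin{equation}\label{goal}
\EE Z_\ell^\vartheta\le C\ell^b .
\end{equation}

Let $1/\tau\in\mathbb N$, divide $[0,1]$ into windows $I$ of length $\tau$, and set $I^-=I-\tau$. We call a window meeting $[0,\sigma]$ \emph{straight} if
\[
\tau\int_{(I^-\cup I)\cap[-1,\sigma]}|\ddot y|\,dt\le\ell .
\]
In that case $|y(s)-y(t)-(s-t)\dot y(t)|\le2\ell$ for $t\in I^-$ and $s\in I\cap[0,\sigma]$.

Let $K\ge0$ be constant in $y$ on the dyadic cubes of side $\ell$. Define $K^*(s,y)=\sup_{|y'-y|\le2\ell}K(s,y')$ and
\[
\cA K(t,y,u):=\frac{1_{\{|u|\le1\}}}\tau\int_IK^*(s,y+(s-t)u)\,ds,\qquad t\in I^- .
\]
Jensen's inequality gives $\|\cA K\|_{L^q}\le C\|K^*\|_{L^q}\le C\|K\|_{L^q}$. For straight $I$,
\begin{equation}\label{line}
\int_{I\cap[0,\sigma]}K(s,y(s))\,ds\le\tau\,\cA K(t,y(t),\dot y(t))\qquad\text{for all }t\in I^- .
\end{equation}

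\subsection{The case $q>p'/2$}
Lowering $q$, we may assume $\vartheta:=q/p'\in(\frac12,1)$. Choose $\tau\in[\frac\ell{2A},\frac\ell A]$, so that all windows meeting $[0,\sigma]$ are straight. Raise \eqref{line} to the power $\vartheta$, average over $t\in I^-$ and sum over $I$. H\"older's inequality yields
\[
\EE Z_\ell^\vartheta\le\frac{(\ell\tau)^\vartheta}\tau\int(\cA K_\ell)^\vartheta g\le C\ell^{2\vartheta-1}\|\cA K_\ell\|_{L^q}^\vartheta\|g\|_{L^p}\le C\ell^{2\vartheta-1}.
\]

\subsection{The case $q\le p'/2$}
Now $p'>n+1$, and $Q_n(p)$ is the second entry of \eqref{Q}. For dyadic $H\ge1$, let $S_H=\{H<K_\ell\le2H\}$, and let $T_H$ be the time which $(t,y(t))$ spends in $S_H$. Then $|S_H|\le CH^{-q}$ and
\[
Z_\ell\le\ell+2\ell\sum_HHT_H .
\]
Each non-empty time slice of $S_H$ contains a cube of side $\ell$, so
\begin{equation}\label{triv}
T_H\le C\ell^{-n}H^{-q}.
\end{equation}

\begin{lem}\label{xray}
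For every $\tau$ with $1/\tau\in\mathbb N$,
\[
\EE T_H\le C\frac{\tau^2}\ell+C\big(\tau^{-n}H^{-2q}\big)^{\frac1{p'+1}} .
\]
\end{lem}
\begin{proof}
At most $2A\tau/\ell$ of the windows meeting $[0,\sigma]$ are not straight, which gives the first term. Put $\theta=\cA1_{S_H}\in[0,1]$. By \eqref{line}, the expected contribution of the straight windows is at most $\int\theta g$.

Write $(1_{S_H})^*=1_{S^*}$ and $m_I=|S^*\cap(I\times\R^n)|$, so that $\sum_Im_I\le CH^{-q}$. Fix $t\in I^-$ and $\lambda\in(0,1)$. If $\theta(t,y,u)>\lambda$, the corresponding line lies in $S^*$ for a set of times in $I$ of measure greater than $\lambda\tau$. The pairs $(s,s')$ of such times with $|s-s'|\ge\lambda\tau/4$ have measure at least $(\lambda\tau)^2/2$. The map
\[
(y,u)\mapsto\big(y+(s-t)u,\ y+(s'-t)u\big)
\]
has Jacobian $|s-s'|^n$. Integrating over $(y,u)$, we find
\[
\tfrac12(\lambda\tau)^2\,|\{\theta(t,\cdot,\cdot)>\lambda\}|\le(\lambda\tau/4)^{-n}m_I^2 .
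\]
Thus the set $R_I=\{t\in I^-,\ \theta>\lambda\}$ satisfies $\tau|R_I|\le C\lambda^{-n-2}\tau^{-n}m_I^2$.

Let $g_I$ be the integral of $g^p$ over $\{t\in I^-\}$. Each $g(t)$ has mass at most $1$, so $\int_{R_I}g\le\min\{\tau,\ g_I^{1/p}|R_I|^{1/p'}\}$. The geometric mean of these two bounds, with weights $\frac1{p'+1}$ and $\frac{p'}{p'+1}$, gives
\[
\int_{R_I}g\le C\big(\lambda^{-n-2}\tau^{-n}m_I^2\,g_I^{p'-1}\big)^{\frac1{p'+1}} .
\]
Sum over $I$ by H\"older's inequality, using $\frac2{p'+1}+\frac{p'-1}{p'+1}=1$. We obtain
\[
\int_{\{\theta>\lambda\}}g\le C\big(\lambda^{-n-2}\tau^{-n}H^{-2q}\big)^{\frac1{p'+1}} .
\]
Since $n+2<p'+1$, integration over $\lambda\in(0,1)$ completes the proof.
\end{proof}

Set $\gamma=1-\frac{4q-n}{2(p'+1)}>0$. The assumption $q>Q_n(p)$ is equivalent to
\begin{equation}\label{gam}
\gamma\,\frac{n-1}{q-1}<1 .
\end{equation}
For small $\epsilon>0$, let $H_*=\ell^{-\frac{n-1}{q-1}-\epsilon}$. By \eqref{triv}, $\sum_{H>H_*}\ell HT_H\le C\ell^{\epsilon(q-1)}$. For $H\le H_*$, Lemma \ref{xray} with $\tau$ comparable to $\ell^\epsilon H^{-1/2}$ gives
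\[
\ell H\,\EE T_H\le C\ell^{2\epsilon}+C\ell^{1-\epsilon}H_*^\gamma .
\]
By \eqref{gam}, the right-hand side is bounded by a positive power of $\ell$ if $\epsilon$ is small. There are at most $C(1+|\log\ell|)$ such values of $H$. This proves \eqref{goal} with $\vartheta=1$.\qed

\section{Proof of Proposition \ref{nobranch}}\label{s5}
Let $s_0=0$ and $N=n+m$. Denote the occupation density of $z$ by $g$, and suppose that $z\ne\bar z$ on a set of positive measure.

\subsection{The regular trajectories}
Let $K=|F|+|\nabla_yF|+\mathcal M|\nabla_yF|$, where $\mathcal M$ is the Hardy--Littlewood maximal function in $y$. Then $K\in L^q$. After setting $K=\infty$ on a null set, we have the standard inequality
\[
|F(s,y)-F(s,y')|\le C|y-y'|\,\big(K(s,y)+K(s,y')\big),
\]
see \cite{CDL}. The occupation density of $\bar z$ is bounded and has bounded support, so $\int K(s,\bar y)\,ds<\infty$ a.s. Restricting and normalising $\PP$, we may assume that $\PP(\Omega)=1$ and that, for some $M$ and all samples,
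\begin{equation}\label{good}
\int_0^{s_1}K(s,\bar y(s))\,ds\le M,\qquad\sup_s|z(s)-\bar z(s)|\ge\frac1M .
\end{equation}
By Gronwall's inequality there is $L$ such that any two samples $\bar z,\bar z'$ satisfy
\begin{equation}\label{bilip}
L^{-1}|\bar z(0)-\bar z'(0)|\le|\bar z(s)-\bar z'(s)|\le L|\bar z(0)-\bar z'(0)| .
\end{equation}
In particular, the curves $\bar z$ starting in a cube of side $\rho$ stay in a tube of volume $C\rho^N$. Hence the law of $\bar z(0)$ has a bounded density.

\subsection{Choice of a tube}
Let $\rho>0$ be small and $r=\Lambda\rho$, where $\Lambda$ is fixed below independently of $\rho$. Define
\[
G_{r,s,y}(\xi):=\frac{F(s,y+r\xi)-F(s,y)}r-\nabla_yF(s,y)\xi,\qquad D_r:=\int_0^{s_1}\|G_{r,s,\bar y(s)}\|^q_{W^{1,q}(B_1)}\,ds .
\]
Continuity of translations in $L^q$ and boundedness of the occupation density of $\bar z$ give $\EE D_r\to0$ as $\rho\to0$.

Partition $\Omega$ into at most $C\rho^{-N}$ sets $\Omega_j$, according to the grid cube of side $\rho$ which contains $\bar z(0)$. Discard those of measure zero. In each $\Omega_j$ choose a sample $\bar z_j$ at which $D_r$ does not exceed its mean over $\Omega_j$. By \eqref{bilip}, the tubes $\mathcal T_j=\{(s,z):|z-\bar z_j(s)|\le r\}$ have overlap bounded independently of $\rho$. So $\sum_j\int_{\mathcal T_j}g^p\le C$.

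For suitable $c,C>0$ independent of $\rho$, each of the conditions
\begin{equation}\label{cell}
\PP(\Omega_j)\ge c\rho^N,\qquad\int_{\mathcal T_j}g^p\le C\,\PP(\Omega_j),\qquad D_r(\bar z_j)\le4\,\EE D_r
\end{equation}
fails only for sets $\Omega_j$ of total measure at most $\frac14$. Fix $j$ satisfying all three, and let $\PP_j=\PP(\,\cdot\,|\,\Omega_j)$.

\subsection{The moving frame}
Put $\zeta=(\zeta_y,\zeta_w)=(z-\bar z_j)/r$ and $G(s,\xi)=G_{r,s,\bar y_j(s)}(\xi)$. Then $\dot\zeta_y$ consists of the first $n$ components of $\zeta_w$, and
\[
\dot\zeta_w=\mathsf B(w)G(s,\zeta_y)+\mathsf B(w)\nabla_yF(s,\bar y_j)\zeta_y+\frac{\mathsf B(w)-\mathsf B(\bar w_j)}rF(s,\bar y_j).
\]
By \eqref{good}, it follows that
\[
|\dot\zeta|\le k(s)|\zeta|+|\mathsf B(w)G(s,\zeta_y)|,\qquad\int_0^{s_1}k\,ds\le A_0,
\]
where $A_0$ depends on neither $\rho$ nor $\Lambda$. Set $\epsilon_0=e^{-A_0}/4$ and $\Lambda=\sqrt N/\epsilon_0$, so that $|\zeta(0)|\le\epsilon_0$ on $\Omega_j$.

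As long as $\int_0^s|\mathsf B(w)G|\le\epsilon_0$, Gronwall's inequality gives $|\zeta(s)|\le\frac12$. For small $\rho$, however, \eqref{good} and \eqref{bilip} imply $\sup|\zeta|>1$. Therefore every sample in $\Omega_j$ has a first time $\sigma\le s_1$ with
\begin{equation}\label{push}
\int_0^\sigma|\mathsf B(w)G(s,\zeta_y)|\,ds=\epsilon_0 .
\end{equation}
On $[0,\sigma]$ we have $|\zeta|\le\frac12$ and $\int|\ddot\zeta_y|\le A_0+1$. By \eqref{cell}, the occupation density $\tilde g$ of $\zeta|_{[0,\sigma]}$ under $\PP_j$ satisfies
\[
\int\tilde g^p\le r^{N(p-1)}\PP(\Omega_j)^{-p}\int_{\mathcal T_j}g^p\le C .
\]
As $\tilde g$ has bounded support, the occupation density of $(\zeta_y,\dot\zeta_y)$ is also bounded in $L^p$.

Extend $\zeta_y$ affinely to $[-1,0]$. These bounds persist, because the law of $\zeta(0)$ under $\PP_j$ has a density bounded independently of $\rho$. Now Proposition \ref{trace}, \eqref{push} and \eqref{cell} give $\epsilon_0\le C(\EE D_r)^{1/q}$. This is impossible for small $\rho$.\qed

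\section{Convex integration scheme}\label{s6}
In this section and the next we prove Proposition \ref{iter}. We represent the defect by bundles of particles which receive a small push. We then subtract these bundles and add others with the same end states, whose push is supplied by a potential.

\subsection{Choice of parameters}
Let $\mu=n(p-1)=n/(p'-1)$.
\begin{lem}
There are $\alpha>1$, $\beta\in[1,\frac{\alpha+1}2)$ and $\nu$ such that
\begin{equation}\label{par}
\max\{0,\ (2\alpha-\beta)\mu-1\}<\nu<\frac{1+\alpha n-q(1+\alpha)}{2q-1}.
\end{equation}
\end{lem}
\begin{proof}
By continuity it suffices to find $\alpha\ge1$ for which the left side is smaller than the right side when $\beta=\frac{\alpha+1}2$. If $\mu\ge1$, take $\alpha=1$. The inequality becomes $\mu(2q-1)<n$, that is, $q<p'/2$. If $\mu<1$, take $\alpha=\frac{2+\mu}{3\mu}$. Then the left side vanishes, and the inequality becomes $q<\frac{1+\alpha n}{1+\alpha}=Q_n(p)$.
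\end{proof}

We use four small parameters $\kappa,\ve,\tau,\delta$, chosen in this order, and set
\[
h:=\delta^\nu,\qquad\ell:=h\delta^\alpha .
\]
From now on, $C$ depends only on $n$, while $C_*$ may also depend on $\alpha$ and $\beta$. The constant in $O(\tau)$ is independent of $\tau$ and $\delta$. The symbols $\lesssim$ and $o(1)$ refer to $\delta\to0$ with everything else fixed.

\subsection{Decomposition of the defect}
Let $R=J-\cF[\phi]g$, and choose $\tilde R\in C_c(\cO)$ with $\|R-\tilde R\|_{L^1}\le r/10$. Write $\tilde R=\sum_\xi b_\xi\,\xi$, where $\xi\in\{\pm e_1,\dots,\pm e_n\}$ and $b_\xi=(\tilde R\cdot\xi)_+$. Fix a compact neighbourhood $\mathcal K\subset\cO$ of $\supp\tilde R$.

Divide $u$-space into cubes $U$ of side $\ve$. For $j=(k,\xi,U)$ with $k\in\mathbb N$ and $k\tau<1$, choose $u_j\in U$ and set
\[
a_j(y,u,E):=\frac\tau\kappa\,b_\xi(k\tau,y,u,E)\,1_U(u).
\]
We keep only the finitely many $j$ with $a_j\ne0$. For small $\tau$, convergence of Riemann sums gives
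\begin{equation}\label{mass}
\|a_j\|_{L^\infty}=O(\tau),\qquad\sum_j\|a_j\|_{L^1}\le\frac{Cr}\kappa .
\end{equation}
For times $s_j$ close to $k\tau$, let $I_j=[s_j-\frac\tau2,s_j+\frac\tau2]$. Let $P_0$ vanish on $(-\infty,-\frac\tau2]$ and satisfy $P_0''=\tau^{-1}1_{[-\tau/2,\tau/2]}$. Then $P_0(t)=t$ for $t\ge\frac\tau2$. Denote by $(g_j^-,J_j^-)$ the bundle of
\[
\gamma^-_z(s)=y+(s-s_j)u+\kappa\xi P_0(s-s_j)
\]
with weight $a_j$, multiplied by $1_{I_j}(s)$. The associated maps $\Phi_s^-$ preserve volume and move points by at most $C(\kappa+\tau)$.

Suppose first that all $s_j=k\tau$. Then $\sum_UJ_j^-(s)=\xi\,b_\xi(k\tau)\circ(\Phi^-_s)^{-1}$ on $I_j$. By uniform continuity, $\sum_jJ_j^-$ is within $r/10$ of $\tilde R$ in $L^1$ for small $\kappa$ and $\tau$. We now make the $s_j$ pairwise distinct, moving them so little that
\begin{equation}\label{cancel}
\Big\|R-\sum_jJ_j^-\Big\|_{L^1}\le\frac{3r}{10}.
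\end{equation}
Each $s$ lies in at most $C\ve^{-n}$ of the intervals $I_j$. For small $\delta$, the inner intervals $I_j'=[s_j-h,s_j+h]\subset I_j$ are pairwise disjoint.

\subsection{The funnel}
The following profile leads the particles into a channel and out again.
\begin{lem}\label{funnel}
For $0<\delta<\frac14$ there is a smooth function $c=c_1+ic_2:\R\to\mathbb C$ with $c(t)=1+it$ for $|t|\ge1$ such that, on $[-1,1]$,
\[
|c|\le C_*(|t|+\delta)^\alpha,\qquad|\dot c|+\int_{-1}^1|\ddot c|\,dt\le C_*,\qquad W:=c_1\dot c_2-c_2\dot c_1\ge\frac{(|t|+\delta)^{2\alpha-\beta}}{C_*} .
\]
\end{lem}
\begin{proof}
We write $c=\varrho e^{i\omega}$, so that $W=\varrho^2\dot\omega$. Let $\langle t\rangle=(t^2+\delta^2)^{1/2}$. On $[-\frac12,\frac12]$ take $\varrho=\langle t\rangle^\alpha$, $\dot\omega=\langle t\rangle^{-\beta}$ and $\omega(0)=0$. Since $\beta\ge1$,
\[
|\dot c|\le C_*\langle t\rangle^{\alpha-\beta},\qquad|\ddot c|\le C_*\langle t\rangle^{\alpha-2\beta}.
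\]
As $\alpha>\beta$ and $\alpha-2\beta>-1$, all bounds hold on this interval.

On $[\frac12,1]$, use a fixed cut-off to interpolate $\varrho$ and $\dot\omega$ to $(1+t^2)^{1/2}$ and $(1+t^2)^{-1}$. Both remain bounded below and bounded in $C^2$, uniformly in $\delta$. Add to $\dot\omega$ a fixed nonnegative bump in $(\frac12,1)$ of integral one, multiplied by a number in $[0,2\pi)$, so that $\omega(1)\in\frac\pi4+2\pi\mathbb Z$. Finally, set $c(-t)=\overline{c(t)}$.
\end{proof}

\subsection{The perturbations}
Fix a smooth function $P$ which vanishes on $(-\infty,-1]$ and whose second derivative is even, supported in $[-1,1]$ and of integral one. Then $P(t)=t$ for $t\ge1$. For each $j$ and $\bar y\in\ve h\mathbb Z^n$, define the centre line
\[
m_{j,\bar y}(s):=\bar y+(s-s_j)u_j+\kappa\xi\,h\delta\,P\Big(\frac{s-s_j}{h\delta}\Big).
\]
For a label $z=(y,u,E)$ with $y\in\bar y+[0,\ve h)^n$ and $u\in U$, set
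\[
\gamma_z^+(s):=m_{j,\bar y}(s)+c_1(t)(y-\bar y)+h\,c_2(t)(u-u_j),\qquad t=\frac{s-s_j}h .
\]
Let $(g_j^+,J_j^+)$ be the bundle of $\gamma^+$ with weight $a_j$, multiplied by $1_{I_j}(s)$.

The curve $\gamma_z^+$ equals $y+(s-s_j)u$ before $I_j'$ and $y+(s-s_j)(u+\kappa\xi)$ after $I_j'$. Hence $\gamma_z^+$ and $\gamma_z^-$ have the same position and velocity at both ends of $I_j$. Writing $m=m_{j,\bar y}$, Lemma \ref{funnel} gives on $I_j'$
\begin{equation}\label{guide}
|\gamma_z^+-m|\le C_*\ve h(|t|+\delta)^\alpha,\qquad|\dot\gamma_z^+-\dot m|+\int_{I_j'}|\ddot\gamma_z^+-\ddot m|\,ds\le C_*\ve .
\end{equation}
In particular, for small $\ve$ we have $|\gamma_z^+-m|<\ell$ whenever $|t|\le\delta$.

Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and define
\[
\psi(s,y):=-\sum_j\sum_{\bar y}\ddot m_{j,\bar y}(s)\cdot\big(y-m_{j,\bar y}(s)\big)\,\chi\Big(\frac{y-m_{j,\bar y}(s)}\ell\Big).
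\]
The inner sum runs over the cubes which meet the $y$-projection of $\supp a_j$. For small $\delta$ we have $4\ell<\ve h$, so the summands have disjoint supports. Therefore
\begin{equation}\label{exact}
-\nabla_y\psi(s,\gamma_z^+(s))=\ddot m(s)\qquad\text{for }s\in I_j'\text{ and }a_j(z)\neq0,
\end{equation}
where both sides vanish for $|t|>\delta$. With $g^\pm=\sum_jg_j^\pm$ and $J^\pm=\sum_jJ_j^\pm$, the new objects are
\[
\phi':=\phi+\psi,\qquad g':=g+g^+-g^-,\qquad J':=J+J^+-J^- .
\]

\section{Proof of the main iterative proposition}\label{s7}
Since the end states match, $(g',J')$ solves \eqref{sub} and $g'\in C(\T;L^1)$. By \eqref{guide}, all bundles are supported in $\mathcal K$ if $\kappa,\ve,\tau$ are small.

\subsection{The potential}
We have $|\dot m|\le1$, $|\partial_s^k\ddot m|\le C\kappa(h\delta)^{-1-k}$ for $k\le2$, and $\ell\le h\delta$. Hence
\begin{equation}\label{psi}
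|\nabla^k\psi|\le\frac{C\kappa}{h\delta}\,\ell^{1-k},\qquad k=0,1,2 .
\end{equation}
Moreover, $|\supp\psi|\lesssim h\delta(\ell/h)^n=h\delta^{1+\alpha n}$. This yields
\[
\|\psi\|_\infty\lesssim\delta^{\alpha-1},\qquad\|\psi\|_{W^{2,q}}^q\lesssim\delta^{\,1+\alpha n-q(1+\alpha)-\nu(2q-1)} .
\]
By \eqref{par}, $\|\psi\|_\cX=o(1)$. In particular, $\phi'\in\cX_\eta$ for small $\delta$. From \eqref{psi} we also get
\begin{equation}\label{imp}
\int_{I_j'}|\nabla\psi(s,\gamma_z^+(s))|\,ds\le C\kappa .
\end{equation}

\subsection{The density}
Split $g^+=g^{\rm in}+g^{\rm out}$, where $g^{\rm in}=\sum_j1_{I_j'}g_j^+$. The maps defining $g^-$ and $g^{\rm out}$ are volume preserving bijections. So \eqref{mass} and the bounded overlap of the $I_j$ give
\begin{equation}\label{outer}
\|g^-\|_{L^\infty}+\|g^{\rm out}\|_{L^\infty}+\sup_s\|g^+(s)\|_{L^1}=O(\tau).
\end{equation}
Since $g$ has a positive lower bound on $\mathcal K$, we obtain $g'\ge(1-\varsigma)g$ for small $\tau$.

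Let $s\in I_j'$. On each cube of labels, the map $z\mapsto(\gamma^+_z(s),\dot\gamma^+_z(s),E)$ is affine with Jacobian $W(t)^n$. By \eqref{guide}, each point lies in the images of at most $C_*$ cubes. Thus $g_j^+(s)\lesssim W(t)^{-n}$, and $g'$ is bounded for fixed $\delta$. The mass of $g_j^+(s)$ is $\|a_j\|_{L^1}$, so
\[
\|g^{\rm in}\|_{L^p}^p\lesssim h\int_{-1}^1W^{-n(p-1)}dt\lesssim\delta^\nu\int_{-1}^1(|t|+\delta)^{-(2\alpha-\beta)\mu}\,dt=o(1)
\]
by \eqref{par}. Hence $(g',J')$ is a subsolution, and \eqref{it1} holds if first $\tau$ and then $\delta$ are small.

\subsection{The new defect}
By \eqref{mass}, \eqref{imp} and \eqref{outer},
\[
\|(g'-g)\nabla\phi'\|_{L^1}\le O(\tau)\big(\|\nabla\phi\|_\infty+\|\nabla\psi\|_{L^1}\big)+C\kappa\sum_j\|a_j\|_{L^1}\le O(\tau)+Cr .
\]
This gives the first bound in \eqref{it2}. For the second, write
\[
J'-\cF[\phi']g'=(R-J^-)+\big(\cF[\phi]-\cF[\phi']\big)g+\cF[\phi']\big(g^--g^{\rm out}\big)+\big(J^+-\cF[\phi']g^{\rm in}\big).
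\]
In $L^1$, the first term is at most $3r/10$ by \eqref{cancel}. The second is $o(1)$, because $g$ is bounded and $\cF$ is continuous. The third is $O(\tau)$ by \eqref{outer}.

For the last term, note that $J_j^+$ vanishes outside $I_j'$. By \eqref{close} and \eqref{exact}, along the curve $\gamma_z^+$ on $I_j'$ we have
\[
\big|\ddot\gamma_z^+-\cF[\phi']\big|\le|\ddot\gamma_z^+-\ddot m|+C|\nabla\phi|+C\eta|\nabla\psi| .
\]
Integrate over $I_j'$ and against $a_j$, and sum over $j$. Using \eqref{mass}, \eqref{guide} and \eqref{imp}, we find
\[
\|J^+-\cF[\phi']g^{\rm in}\|_{L^1}\le\Big(C_*\frac\ve\kappa+C\eta\Big)r+o(1).
\]
The constant in front of $\eta$ depends only on $n$. We fix $\eta$ with $C\eta\le\frac1{20}$ and, given $\kappa$, choose $\ve$ with $C_*\ve/\kappa\le\frac1{20}$. Altogether,
\[
\|J'-\cF[\phi']g'\|_{L^1}\le\frac{2r}5+O(\tau)+o(1)<\frac r2
\]
if first $\tau$ and then $\delta$ are small enough. This proves Proposition \ref{iter}.\qed

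\begin{thebibliography}{99}
\bibitem{A} L. Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.} 158 (2004).
\bibitem{ACF} L. Ambrosio, M. Colombo, A. Figalli. Existence and uniqueness of maximal regular flows for non-smooth vector fields. \emph{Arch. Ration. Mech. Anal.} 218 (2015).
\bibitem{ACF2} L. Ambrosio, M. Colombo, A. Figalli. On the Lagrangian structure of transport equations: the Vlasov--Poisson system. \emph{Duke Math. J.} 166 (2017).
\bibitem{B} F. Bouchut. Renormalized solutions to the Vlasov equation with coefficients of bounded variation. \emph{Arch. Ration. Mech. Anal.} 157 (2001).
\bibitem{BCD} E. Bru\`e, M. Colombo, C. De Lellis. Positive solutions of transport equations and classical nonuniqueness of characteristic curves. \emph{Arch. Ration. Mech. Anal.} 240 (2021).
\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar. Sharp nonuniqueness in the transport equation with Sobolev velocity field. arXiv:2405.01670.
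\bibitem{CC} L. Caravenna, G. Crippa. A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation. arXiv:1812.06817.
\bibitem{CJ} N. Champagnat, P.-E. Jabin. Well-posedness in any dimension for Hamiltonian flows with non $BV$ force terms. \emph{Comm. Partial Differential Equations} 35 (2010).
\bibitem{CDL} G. Crippa, C. De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.} 616 (2008).
\bibitem{DL} R. J. DiPerna, P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).
\bibitem{D} S. W. Drury. $L^p$ estimates for the X-ray transform. \emph{Illinois J. Math.} 27 (1983).
\bibitem{GS} V. Giri, M. Sorella. Non-uniqueness of integral curves for autonomous Hamiltonian vector fields. arXiv:2108.05050.
\bibitem{H} M. Hauray. On Liouville transport equation with a force field in $BV_{loc}$. arXiv:1310.0976.
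\bibitem{Ke} A. S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.
\bibitem{K} A. Kumar. Nonuniqueness of trajectories on a set of full measure for Sobolev vector fields. arXiv:2301.05185.
\bibitem{Li} X. Li. Sharp nonuniqueness for the Vlasov--Navier--Stokes system. arXiv:2611.18554.
\bibitem{MSa} S. Modena, G. Sattig. Convex integration solutions to the transport equation with full dimensional concentration. \emph{Ann. Inst. H. Poincar\'e C} 37 (2020).
\bibitem{MSz} S. Modena, L. Sz\'ekelyhidi Jr. Non-uniqueness for the transport equation with Sobolev vector fields. \emph{Ann. PDE} 4 (2018).
\bibitem{PS} J. Pitcho, M. Sorella. Almost everywhere non-uniqueness of integral curves for divergence-free Sobolev vector fields. arXiv:2108.03194.
\end{thebibliography}
\end{document}
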